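\documentclass[11pt,a4paper,reqno]{article}
\usepackage[a4paper,width=150mm,top=25mm,bottom=30mm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Pp}{\mathrm P_p}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\din}{\partial^{\mathrm{in}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\numberwithin{equation}{section}

\begin{document}
\title{Exact decay rates for finite clusters\\ in supercritical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

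\begin{abstract}
Supercritical sharpness gives the probability that a finite percolation cluster is large, up to a multiplicative constant in the exponent. We obtain the exponent up to a factor $1+o(1)$. On every infinite transitive graph and for every $p\in(p_c,1)$, the radius of a finite cluster has an exact exponential rate of decay. On every transitive graph of polynomial growth of degree $d\ge2$, the probability of a finite cluster of volume at least $n$ is $\exp(-(w+o(1))n^{(d-1)/d})$, where $w$ is given by an isoperimetric problem in the asymptotic cone of the graph. Moreover, a large finite cluster is close to a solution of this problem. This extends the Wulff construction from $\ZZ^d$ to all such graphs. The main tool is an exactly submodular version of the cost of an interface.
\end{abstract}

\section{Introduction}

\subsection{General context}\label{sec:context}

Let $G=(V,E)$ be an infinite, connected, locally finite, vertex-transitive graph with an origin $o$. Under $\Pp$, edges are open independently with probability $p$. Write $\cC_x$ for the vertex set of the open cluster of $x$, $\theta=\Pp[|\cC_o|=\infty]$ for the percolation probability, and $p_c$ for the critical parameter. The ball of radius $n$ around $x$ is $B_n(x)$, and $B_n=B_n(o)$. The edge boundary of $S\subset V$ is $\partial S$.

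\paragraph{Supercritical sharpness}
Contreras, Martineau and Tassion \cite[Theorems 1.1 and 1.2]{CMT} proved that if $|B_n|\asymp n^d$ with $d\ge2$ and $p>p_c$, then for some $c>0$ and all $n\ge1$,
\begin{equation}\label{eq:CMT}
\Pp[o\lr\partial B_n,\ o\nlr\infty]\le e^{-cn},\qquad
\Pp[n\le|\cC_o|<\infty]\le e^{-cn^{(d-1)/d}}.
\end{equation}
Martineau and Panagiotis \cite{MP} made these bounds locally uniform in the graph, and Hermon and Hutchcroft \cite{HH} treated nonamenable graphs. Recently, Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite[Theorem 1]{DERST} showed that on every infinite transitive graph, for $p>p_c$,
\begin{equation}\label{eq:DERST}
\Pp[o\lr\partial B_n,\ o\nlr\infty]\le e^{-cn},\qquad
\Pp[n\le|\cC_o|<\infty]\le e^{-c\Phi(n)},
\end{equation}
where $\Phi(n)=\min\{|\partial S|:n\le|S|<\infty\}$. For $p<1$, the reverse inequalities hold with other constants. These results do not say whether the normalised logarithms converge.

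\paragraph{Exact rates}
On the hypercubic lattice they do. For the radius, see \cite{CCN} and \cite[Chapter 8]{Gri}. For the volume, this is part of the Wulff construction, due to Alexander, Chayes and Chayes \cite{ACC} for $d=2$ and to Cerf \cite{Cerf00,Cerf06} for $d\ge3$. A large finite cluster fills a droplet of least surface energy, and this energy is the rate. Our aim is to prove such statements beyond the lattice.

\paragraph{Geometric framework: the asymptotic cone}
Suppose that $G$ has polynomial growth. We describe the space in which the droplet lives. By Trofimov's theorem \cite{Tro}, in the form of \cite[Theorem 2.1]{TT}, $V$ has an invariant partition into finite blocks on which $\mathrm{Aut}(G)$ acts through a finitely generated virtually nilpotent group with finite stabilisers. Fix a torsion-free nilpotent subgroup $\Gamma$ of finite index. It acts freely on the blocks, with finitely many orbits. Let $V_0\ni o$ be the union of one block from each orbit, let $\kappa=|V_0|$, and define $\pi:V\to\Gamma$ by $\pi=g$ on $gV_0$. For each $g\in\Gamma$ fix an automorphism of $G$ inducing it, also written $g$. Thus $\pi$ is $\kappa$-to-one and $\pi(gx)=g\pi(x)$.

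We use the following classical facts; see \cite{CG,Gui,Bre}. Mal'cev coordinates adapted to the lower central series identify $\Gamma$ with $\ZZ^m$, as a subgroup of a group $(\RR^m,\cdot)$. The coordinates have integer weights $1=w_1=\dots=w_r<w_{r+1}\le\dots\le w_m$, and
\begin{equation}\label{eq:law}
(g\cdot g')_i=g_i+g_i'+P_i(g,g').
\end{equation}
Here $P_i$ is a polynomial of weighted degree at most $w_i$, each monomial of which involves both $g$ and $g'$. In particular, $P_i$ depends only on coordinates of weight less than $w_i$. The growth exponent of $G$ is $d=\sum_iw_i$. Word length in $\Gamma$ is comparable to $\|g\|=\max_i|g_i|^{1/w_i}$, so that
\begin{equation}\label{eq:QI}
C^{-1}\|\pi(x)^{-1}\pi(y)\|\le\dist(x,y)\le C\big(1+\|\pi(x)^{-1}\pi(y)\|\big).
\end{equation}

Let $\delta_R\xi=(R^{w_i}\xi_i)_i$. As $R\to\infty$, the coefficients of the group laws $\xi\cdot_R\eta=\delta_{1/R}(\delta_R\xi\cdot\delta_R\eta)$ converge to those of a group law $*$, and likewise for the inverse maps. The Carnot group $(\RR^m,*)$ is the \emph{asymptotic cone} of $G$ \cite{Pan}. The dilations $\delta_R$ are automorphisms of it, and Lebesgue measure $|\cdot|$ is invariant under left and right translations. The \emph{horizontal gradient} of a smooth function is
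\[
\nabla U(\xi)=\Big(\tfrac{d}{dt}U(\xi*te_i)\big|_{t=0}\Big)_{1\le i\le r}\in\RR^r .
\]

\subsection{Main results}

The first result sharpens the radius bound in \eqref{eq:CMT} and \eqref{eq:DERST}. It needs no growth assumption.

\begin{theorem}\label{thm:radius}
Let $G$ be an infinite transitive graph and $p\in(p_c,1)$. There exists $\mu\in(0,\infty)$ such that
\[
\Pp[o\lr\partial B_n,\ o\nlr\infty]=e^{-(\mu+o(1))n}.
\]
\end{theorem}

For graphs of polynomial growth, we define in \eqref{eq:tau} a \emph{surface tension} $\tau:\RR^r\to[0,\infty)$, which depends on $p$. For $\Omega\subset\RR^m$ of finite measure, set
\begin{gather*}
\Per(\Omega)=\inf\Big\{\liminf_{j}\int\tau(\nabla U_j)\ :\ U_j\in C_c^\infty(\RR^m),\ U_j\to\one_\Omega\text{ in }L^1\Big\},\\
I=\inf\{\Per(\Omega):|\Omega|=1\}.
\end{gather*}
A \emph{minimiser} is a set with $|\Omega|=1$ and $\Per(\Omega)=I$.

\begin{theorem}\label{thm:volume}
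Let $G$ be a transitive graph of polynomial growth with $d\ge2$, and let $p\in(p_c,1)$. Then $\tau$ is a norm, $0<I<\infty$, and
\[
\Pp[n\le|\cC_o|<\infty]=\exp\Big(-(I+o(1))\Big(\frac n{\kappa\theta}\Big)^{\frac{d-1}d}\Big).
\]
\end{theorem}

To describe the shape of the cluster, put $R=(n/\kappa\theta)^{1/d}$. For $A\subset V$ finite and $g\in\Gamma$, let $\lambda_{A,g}$ be the measure on $\RR^m$ obtained by placing a mass $1/n$ at $\delta_{1/R}(g\pi(x))$ for each $x\in A$. Set
\[
\mathsf{err}_n(A)=\inf\big\{\|\lambda_{A,g}-\one_\Omega\,d\xi\|_{\mathrm{BL}}:\ g\in\Gamma,\ \Omega\text{ a minimiser}\big\},
\]
where $\|\cdot\|_{\mathrm{BL}}$ is the bounded Lipschitz norm, which metrises weak convergence of finite measures.

\begin{theorem}\label{thm:shape}
Under the assumptions of Theorem~\ref{thm:volume}, minimisers exist. For every $\varepsilon>0$ there is $c>0$ such that, for all large $n$,
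\[
\Pp\big[\mathsf{err}_n(\cC_o)\ge\varepsilon\ \big|\ n\le|\cC_o|<\infty\big]\le\exp\big(-cn^{\frac{d-1}d}\big).
\]
\end{theorem}

\subsection{Comments}

\paragraph{Previous work on hypercubic lattices}
For the nearest-neighbour lattice $\ZZ^d$, the three theorems are contained in the works cited above. Much finer asymptotics for finite connections are now available there \cite{AK,FH}. The proofs of the Wulff construction in dimension $d\ge3$ cover the boundary of a droplet by almost flat pieces, using De Giorgi's rectifiability theorem. In Carnot groups of higher step, the corresponding theory is far less complete. In addition, the dilations $\delta_R$ need not be automorphisms of $(\RR^m,\cdot)$.

\paragraph{Convexity in place of rectifiability}
We measure the cost of an interface by a set function which is exactly submodular. Its extension to real functions is therefore convex, and averaging a droplet over its translates does not increase the cost. The average is smooth, so only linear functions remain to be understood. This also gives a short proof of the Wulff theorem on $\ZZ^d$.

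\paragraph{Borrowed ingredients}
Submodularity is deduced from the inequality of van den Berg, H\"aggstr\"om and Kahn \cite{BHK}. Its one-sided analogue, for $S\mapsto-\log\Pp[s\nlr S]$, is in \cite{BK}. The use of submodularity to pass from discrete to continuous perimeters is familiar in the calculus of variations \cite{CGL}. Our marks are a ghost field, as in \cite{AB}. Section~\ref{sec:tension} adapts the slicing arguments of \cite{Cerf06,BIV}, and Section~\ref{sec:central} uses concentration--compactness \cite{Lions}. The proofs rely on \eqref{eq:CMT}, \eqref{eq:DERST} and the local uniqueness estimate of \cite{CMT}, and do not reprove them.

\paragraph{The minimisers}
When $\Gamma$ is abelian, for instance for any Cayley graph of $\ZZ^d$, the minimisers are the translates of one dilate of the Wulff crystal $\{\xi:\langle\xi,\nu\rangle\le\tau(\nu)\text{ for all }\nu\}$; see \cite{FM}. In the non-abelian case we do not identify them or prove uniqueness. For the Heisenberg group this is an anisotropic form of Pansu's isoperimetric problem.

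\paragraph{Related works}
Mukherjee \cite{Muk} studies the deterministic problem of minimising the boundary of a finite set in a Cayley graph of polynomial growth, and its limit under rescaling. We do not use that work. Limit shapes in the asymptotic cone also occur in first passage percolation \cite{BT}.

\subsection{Definitions and notation}\label{sec:def}

We fix $p\in(p_c,1)$, set $\beta=-\log(1-p)$, and write $\Delta$ for the degree of $G$. \emph{Except in Section~\ref{sec:radius}, $G$ has polynomial growth with $d\ge2$.} Constants $c,C$ may change from line to line. Unless stated otherwise, they depend only on $G$, $p$ and the coordinates chosen above. The set of vertices of $\Lambda$ with a neighbour outside $\Lambda$ is $\din\Lambda$.

\paragraph{Tiles and rescaling}
For an integer $L\ge1$, let
\[
Q_L=\{g\in\ZZ^m:0\le g_i<L^{w_i}\text{ for all }i\},\qquad\Lambda_L=\pi^{-1}(Q_L).
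\]
An \emph{$L$-tile} is a set $z\Lambda_L$ with $z\in\delta_L\ZZ^m$, and $z$ is its \emph{corner}. It has $\kappa L^d$ vertices. For $T\subset V$, let $T^{[L]}$ be the union of the $L$-tiles that have more than half of their vertices in $T$. For $\nu\in\RR^r$, let $\ell_\nu(x)=\sum_{i\le r}\nu_i\pi(x)_i$. This function is $C|\nu|$-Lipschitz on $G$, and $\ell_\nu\circ g-\ell_\nu$ is constant for each $g\in\Gamma$.

Given a scale $R$, write $[x]=\delta_{1/R}\pi(x)$. We represent $T\subset V$ by the function
\[
f_T(\xi)=\kappa^{-1}\big|T\cap\pi^{-1}(\lfloor\delta_R\xi\rfloor)\big|,\qquad\text{so that}\quad\int f_T=\frac{|T|}{\kappa R^d}.
\]
When $R\to\infty$ along a sequence, we usually omit the dependence of sets and parameters on $R$.

\paragraph{Separation costs}
Let $\Lambda\subset V$ and $\mathbf q\in[0,1]^\Lambda$. Mark each $x\in\Lambda$ with probability $\mathbf q_x$, independently of everything else. The \emph{separation cost} of $S\subset V$ is
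\begin{equation}\label{eq:cost}
-\log\mathbb P[\text{no open path in $\Lambda$ joins a marked vertex of $S$ to a marked vertex of $\Lambda\setminus S$}].
\end{equation}
We denote it by $F_h^\Lambda(S)$ when $\mathbf q\equiv1-e^{-h}$, and by $D^\Lambda(S)$ when $\mathbf q=\one_{\din\Lambda}$. For finite $\Lambda$, any separation cost $F$ is extended to real functions by
\begin{equation}\label{eq:ext}
F(u)=\int_{-\infty}^\infty F(\{u>t\})\,dt .
\end{equation}

\paragraph{Surface tension}
We set
\begin{equation}\label{eq:tau}
\tau_L(\nu)=L^{-d}D^{\Lambda_L}(\ell_\nu),\qquad\tau(\nu)=\lim_{L\to\infty}\tau_L(\nu).
\end{equation}
Proposition~\ref{prop:tension} shows that the limit exists and is a seminorm. The functional $\Per$ is left-invariant and satisfies $\Per(\delta_s\Omega)=s^{d-1}\Per(\Omega)$. Since $|\delta_s\Omega|=s^d|\Omega|$,
\begin{equation}\label{eq:iso}
\Per(\Omega)\ge I|\Omega|^{(d-1)/d}.
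\end{equation}
A Euclidean ball has finite perimeter, so $I<\infty$.

\subsection{Organisation of the paper}

Theorems~\ref{thm:volume} and~\ref{thm:shape} rest on the following sharp isoperimetric inequality for separation costs.

\begin{proposition}\label{prop:main}
Let $K<\infty$ and let $R\to\infty$ along a sequence. Let $h=h(R)$ satisfy $h\to0$ and $hR\to\infty$. Let $T=T(R)$ be finite sets with $|\partial T|\le KR^{d-1}$ and $|T|\ge(1-o(1))\kappa R^d$. Then
\[
\liminf R^{1-d}F_h^V(T)\ge I .
\]
If $I>0$ and $R^{1-d}F^V_h(T)\to I$, then there are $g=g(R)\in\Gamma$ and a minimiser $\Omega$ such that $f_{gT}\to\one_\Omega$ in $L^1$ along a subsequence.
\end{proposition}

\paragraph{\it Section~\ref{sec:geom}: Geometric lemmas}
We collect facts about tiles, rescaling and cutsets.

\paragraph{\it Section~\ref{sec:convex}: Convexity via conditional association}
We prove that separation costs are submodular. This is the key step.

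\paragraph{\it Section~\ref{sec:tension}: Surface tension via slicing}
We construct $\tau$ and show that it bounds from below the cost of a linear function when the marks are sparse.

\paragraph{\it Section~\ref{sec:central}: Proof of Proposition~\ref{prop:main}}
We smooth each macroscopic piece of $T$ and add up the costs.

\paragraph{\it Section~\ref{sec:cutset}: A priori bound on closed cutsets}
We show that a finite cluster is unlikely to need a large closed cutset to surround it.

\paragraph{\it Sections~\ref{sec:volume} and~\ref{sec:radius}: Proofs of the theorems}
The first treats the volume and the shape. The second treats the radius, and does not depend on Sections~\ref{sec:geom}--\ref{sec:volume}.

\section{Geometric lemmas}\label{sec:geom}

\subsection{Tiles}

\begin{lemma}\label{lem:tiles}
The $L$-tiles partition $V$ and have diameter at most $CL$. For $s\ge1$, at most $CsL^{d-1}$ vertices of a tile lie within distance $s$ of its complement.
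\end{lemma}

\begin{proof}
Given $g\in\Gamma$, the equation $g=z\cdot q$ with $z\in\delta_L\ZZ^m$ and $q\in Q_L$ has a unique solution. Indeed, by \eqref{eq:law} it is solved one coordinate at a time, by Euclidean division by $L^{w_i}$. The diameter bound follows from \eqref{eq:QI}.

For the last claim we may assume $s\le L$. If $q\in Q_L$ and $\|g\|\le Cs$, then \eqref{eq:law} gives $|(q\cdot g)_i-q_i|\le C'sL^{w_i-1}$. So if $q\cdot g\notin Q_L$, some $q_i$ is within $C'sL^{w_i-1}$ of an end of its range. There are $O(sL^{d-1})$ such $q$.
\end{proof}

\begin{lemma}\label{lem:poincare}
For finite $T\subset V$ and $L\ge1$, we have $|T\triangle T^{[L]}|\le CL|\partial T|$. Consequently $|T|\le C|\partial T|^{d/(d-1)}$.
\end{lemma}

\begin{proof}
Let $N(g)$ be the number of pairs $(x,y)$ with $\pi(y)=\pi(x)g$ and $\one_T(x)\ne\one_T(y)$. Averaging the triangle inequality over the $\kappa$ possible intermediate vertices gives $N(gg')\le N(g)+N(g')$. If $g$ is the identity or a generator, the pairs counted are at bounded distance, so $N(g)\le C|\partial T|$. Hence $N(g)\le CL|\partial T|$ for each of the $O(L^d)$ elements $g$ of $Q_L^{-1}Q_L$. Summing over the $L$-tiles $\Lambda$,
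\[
|T\triangle T^{[L]}|\le\sum_\Lambda\frac{2|\Lambda\cap T||\Lambda\setminus T|}{|\Lambda|}\le\frac1{\kappa L^d}\sum_{g\in Q_L^{-1}Q_L}N(g)\le CL|\partial T|.
\]
For the second claim take $L=\lceil(2|T|)^{1/d}\rceil$, for which $T^{[L]}=\emptyset$.
\end{proof}

\subsection{Rescaling}

By \eqref{eq:QI}, $[x]$ stays bounded if and only if $\dist(o,x)=O(R)$. Together with the convergence of $\cdot_R$ to $*$, \eqref{eq:QI} also gives the following. For every compact set and every $\varepsilon>0$ there is $\eta>0$ such that, for large $R$ and $[x]$ in that compact set,
\begin{equation}\label{eq:unif}
\dist(x,y)\le\eta R\ \Rightarrow\ |[x]-[y]|\le\varepsilon,\qquad
|[x]-[y]|\le\eta\ \Rightarrow\ \dist(x,y)\le\varepsilon R .
\end{equation}

\begin{lemma}\label{lem:compact}
Let $R\to\infty$, and let $T$ be finite with $|\partial T|\le KR^{d-1}$. Along a subsequence, $f_T$ converges in $L^1_{\mathrm{loc}}$ to the indicator of a set of finite measure.
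\end{lemma}

\begin{proof}
Fix $\varepsilon>0$ and let $L=\lceil\varepsilon R\rceil$. By Lemma~\ref{lem:poincare}, $\|f_T-f_{T^{[L]}}\|_1\le CK\varepsilon$ for large $R$. For $a\in\ZZ^m$, the function representing the tile with corner $\delta_La$ converges almost everywhere to the indicator of $\delta_\varepsilon(a*[0,1)^m)$. On a given compact set, only a fixed finite set of indices $a$ contributes. So $f_{T^{[L]}}$ converges in $L^1_{\mathrm{loc}}$ to an indicator along a subsequence. Conclude by a diagonal argument as $\varepsilon\to0$. The limit is integrable because $|T|=O(R^d)$.
\end{proof}

\begin{lemma}\label{lem:taylor}
Let $U_R\to U$ in $C^1_{\mathrm{loc}}(\RR^m)$, let $u(x)=U_R([x])$, and let $L=o(R)$. Uniformly over $x\in\Lambda_L$ and over $z\in\Gamma$ with $\xi=\delta_{1/R}z$ in a given compact set,
\[
u(zx)=U_R(\xi)+R^{-1}\ell_{\nabla U(\xi)}(x)+o(L/R).
\]
\end{lemma}

\begin{proof}
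We have $u(zx)=U_R(\xi\cdot_R[x])$. The functions $(\xi,\eta)\mapsto U_R(\xi\cdot_R\eta)$ converge in $C^1_{\mathrm{loc}}$ to $U(\xi*\eta)$. Expand to first order at $\eta=0$. The first $r$ coordinates of $[x]$ are $\pi(x)_i/R=O(L/R)$, and the others are $O(L^2/R^2)$.
\end{proof}

\subsection{Cutsets}

A set of vertices is \emph{$k$-connected} if it becomes connected when vertices at distance at most $k$ are declared adjacent. The next lemma is due to Babson and Benjamini \cite{BB}; we give Tim\'ar's argument \cite{Tim}.

\begin{lemma}\label{lem:timar}
The graph $G$ is one-ended. There is $k_0$ such that, whenever $S$ and $V\setminus S$ are both connected, the endpoints of the edges of $\partial S$ form a $k_0$-connected set.
\end{lemma}

\begin{proof}
By the proof of \cite[Lemma 2.1]{CMT}, $G$ is one-ended and, for some $k_0$, every cycle is a sum modulo $2$ of cycles of length at most $k_0$. Suppose that $\partial S$ splits into nonempty parts $\Pi_1,\Pi_2$ at distance more than $k_0$. A short cycle meets at most one part, so it has an even number of edges in $\Pi_1$. The same then holds for every cycle. But since $S$ and $V\setminus S$ are connected, some cycle has exactly one edge in each part.
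\end{proof}

\section{Convexity via conditional association}\label{sec:convex}

\begin{proposition}\label{prop:convex}
Let $\Lambda$ be finite and let $F$ be a separation cost on $\Lambda$, as in \eqref{eq:cost}. Then, for all $S,S'\subset\Lambda$,
\[
F(S\cup S')+F(S\cap S')\le F(S)+F(S').
\]
Consequently, the extension \eqref{eq:ext} is a seminorm on $\RR^\Lambda$ that vanishes on constants.
\end{proposition}

We use \cite[Theorem 1.5]{BHK}, which reads as follows. Consider independent bond percolation on a finite graph, with arbitrary edge probabilities, and two distinct vertices $s,t$. Let $\varphi,\psi$ be functions of the open edge clusters of $s$ and $t$, both increasing in the former and decreasing in the latter. Then $\varphi$ and $\psi$ are nonnegatively correlated conditionally on $s\nlr t$.

\begin{proof}[Proof of Proposition~\ref{prop:convex}]
Write $Z(S)=e^{-F(S)}$. Submodularity can be checked on pairs of elements, so it suffices to prove that, for distinct $x,y\in\Lambda\setminus S$,
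\begin{equation}\label{eq:lattice}
Z(S\cup\{x\})\,Z(S\cup\{y\})\le Z(S)\,Z(S\cup\{x,y\}).
\end{equation}
Add four vertices $s,t,x',y'$ to the graph induced on $\Lambda$. Join $s$ to every vertex of $S$, $t$ to every vertex of $\Lambda\setminus(S\cup\{x,y\})$, $x'$ to $x$, and $y'$ to $y$. Each vertex of $\Lambda$ has received one new edge. Declare this edge open if the vertex is marked. The result is an independent bond percolation.

Let $Z_0=\mathbb P[s\nlr t]$, which is positive since $p<1$, and let $\langle\cdot\rangle$ denote expectation given $s\nlr t$. For $v\in\{x,y\}$, put $a_v=\one\{v'\nlr t\}$ and $b_v=\one\{v'\nlr s\}$. The cited theorem applies to any two of the functions $a_x,a_y,-b_x,-b_y$. Therefore
\begin{align*}
Z(S\cup\{x,y\})&=\mathbb P[\{s,x',y'\}\nlr t]=Z_0\langle a_xa_y\rangle\ge Z_0\langle a_x\rangle\langle a_y\rangle,\\
Z(S)&=\mathbb P[s\nlr\{t,x',y'\}]=Z_0\langle b_xb_y\rangle\ge Z_0\langle b_x\rangle\langle b_y\rangle,\\
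Z(S\cup\{x\})&=\mathbb P[\{s,x'\}\nlr\{t,y'\}]\le Z_0\langle a_xb_y\rangle\le Z_0\langle a_x\rangle\langle b_y\rangle,\\
Z(S\cup\{y\})&=\mathbb P[\{s,y'\}\nlr\{t,x'\}]\le Z_0\langle b_xa_y\rangle\le Z_0\langle b_x\rangle\langle a_y\rangle.
\end{align*}
These four lines give \eqref{eq:lattice}.

As $F(\emptyset)=F(\Lambda)=0$, formula \eqref{eq:ext} is the Lov\'asz extension of $F$. The Lov\'asz extension of a submodular function is convex \cite{Lov}. It is clearly positively homogeneous and zero on constants. It is even because $F(S)=F(\Lambda\setminus S)$.
\end{proof}

Separation costs are invariant under automorphisms acting on both $\Lambda$ and $S$. We need three further properties.

\begin{lemma}\label{lem:basic}
The following hold for finite $\Lambda$ and real functions $u,u'$. Items (a) and (b) also hold for $\Lambda=V$ and indicators of finite sets.
\begin{enumerate}[label=(\alph*)]
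\item $F_h^\Lambda(u)$ is nondecreasing in $h$, and $F_h^\Lambda(u)\ge\sum_iF_h^{\Lambda^i}(u)$ for disjoint subsets $\Lambda^i$ of $\Lambda$.
\item $|F_h^\Lambda(u)-F_h^\Lambda(u')|\le h\sum_{x\in\Lambda}|u(x)-u'(x)|$.
\item If $(\Lambda^i)$ is a partition of $\Lambda$, then $D^\Lambda(u)\le\sum_iD^{\Lambda^i}(u)+\beta\sum_{xy}|u(x)-u(y)|$, where the last sum is over the edges joining two different parts.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:ext} it is enough to consider sets $S,S'$. Item (a) follows from inclusion of events and independence.

For (b), condition on the absence of marks in $S\triangle S'$. This has probability $e^{-h|(S\triangle S')\cap\Lambda|}$. It can only increase the probability of the event in \eqref{eq:cost}, and it makes the events for $S$ and $S'$ coincide.

For (c), require the event defining $D^{\Lambda^i}(S)$ for every $i$, and require that the edges of $\partial S$ between different parts be closed. These requirements are independent. When they hold, any two successive visits of an open path in $\Lambda$ to $\bigcup_i\din\Lambda^i$ are both in $S$ or both outside $S$. This union contains $\din\Lambda$.
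\end{proof}

\section{Surface tension via slicing}\label{sec:tension}

The costs $F_h$ are superadditive and the costs $D$ are almost subadditive. The next proposition links them.

\begin{proposition}\label{prop:tension}
The functions $\tau_L$ converge locally uniformly to a seminorm $\tau$. For every $M\ge2$, every $L$ large enough in terms of $M$, and every $\nu\in\RR^r$,
\begin{equation}\label{eq:cell}
L^{-d}F_{M/L}^{\Lambda_L}(\ell_\nu)\ge\tau(\nu)-C|\nu|\frac{\log M}{\sqrt M}.
\end{equation}
\end{proposition}

\begin{proof}
Each $\tau_L$ is a seminorm by Proposition~\ref{prop:convex}. Lemma~\ref{lem:basic}(c), applied to the partition into singletons, gives $\tau_L(\nu)\le C|\nu|$. For $L'\ge L$, partition $\Lambda_{L'}$ into the $L$-tiles it contains and singletons. Lemmas~\ref{lem:tiles} and~\ref{lem:basic}(c) give
\[
\tau_{L'}(\nu)\le\tau_L(\nu)+C|\nu|(1/L+L/L').
\]
Letting $L'\to\infty$ and then $L\to\infty$ proves convergence. It is locally uniform since the $\tau_L$ are uniformly Lipschitz.

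To prove \eqref{eq:cell} we may take $|\nu|=1$. Write $\Lambda=\Lambda_L$ and $h=M/L$. All clusters and paths below are in $\Lambda$. Fix $t\in\RR$, let $H=\{x\in\Lambda:\ell_\nu(x)>t\}$, and let $\Sigma$ be the set of edges between $H$ and $\Lambda\setminus H$. Their endpoints satisfy $|\ell_\nu-t|\le C$. Some $|\nu_i|$ is at least $r^{-1/2}$, and fixing all other coordinates leaves boundedly many values for the $i$th one. Hence $|\Sigma|\le b:=CL^{d-1}$.

\medskip\noindent\emph{Step 1: from marks to approximation in volume.}
Let
\[
X=\sum_{\cC}\min(|\cC\cap H|,|\cC\setminus H|),
\]
the sum being over clusters. At most $b$ terms are nonzero, since each corresponding cluster contains an edge of $\Sigma$. The event defining $F^\Lambda_h(H)$ requires that, for each cluster, $\cC\cap H$ or $\cC\setminus H$ be free of marks. Given the edges, it thus has probability at most $2^be^{-hX}$. Let $x_0=(\beta+1)b/h$. Then $2^be^{-hx_0}\le e^{-\beta b}\le\Pp[X=0]$, because $X=0$ when $\Sigma$ is closed. It follows that
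\begin{equation}\label{eq:step1}
e^{-F_h^\Lambda(H)}\le2\,\Pp[X\le x_0].
\end{equation}

\noindent\emph{Step 2: choosing a slice.}
Let $Y_j=\{x\in\Lambda:\dist(x,V\setminus\Lambda)=j\}$ and $J=\lceil L/\sqrt M\rceil$. Suppose $X\le x_0$. The union $T$ of the clusters with a majority of their vertices in $H$ satisfies $|T\triangle H|\le x_0$. By Markov's inequality there is $j\in\{1,\dots,J\}$ such that $|Y_j|\le3|\Lambda|/J$ and the set $W=Y_j\cap(T\triangle H)$ has at most $3x_0/J$ elements. Thus, for a suitable $a=CL^{d-1}/\sqrt M$,
\begin{equation}\label{eq:slice}
j\le J,\qquad|Y_j|\le Ma,\qquad W\subset Y_j,\qquad|W|\le a .
\end{equation}
Moreover, the following decreasing event occurs:
\[
\mathcal E_{j,W}=\{(Y_j\setminus W)\cap H\nlr(Y_j\setminus W)\setminus H\}.
\]
At most $J(eM)^a$ pairs satisfy \eqref{eq:slice}. So there is a deterministic such pair with
\begin{equation}\label{eq:step2}
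\Pp[X\le x_0]\le J(eM)^a\,\Pp[\mathcal E_{j,W}].
\end{equation}

\noindent\emph{Step 3: sealing the slice.}
Let $e_t$ be the number of edges of $\Sigma$ inside $Y_1\cup\dots\cup Y_J$. Suppose that $\mathcal E_{j,W}$ occurs, that these $e_t$ edges are closed, and that all edges touching $W$ are closed. Consider two successive visits of an open path to $Y_1\cup\dots\cup Y_j$. Either they are joined by an open edge, or they both lie in $Y_j\setminus W$. In both cases they are on the same side of $H$. As $Y_1=\din\Lambda$, the event defining $D^\Lambda(H)$ occurs. By Harris' inequality,
\[
e^{-D^\Lambda(H)}\ge e^{-\beta(e_t+\Delta a)}\,\Pp[\mathcal E_{j,W}].
\]
Combining this with \eqref{eq:step1} and \eqref{eq:step2},
\[
D^\Lambda(H)\le F_h^\Lambda(H)+\beta e_t+CL^{d-1}\frac{\log M}{\sqrt M}+\log(2J).
\]
Integrate over $t$ between $\min_\Lambda\ell_\nu$ and $\max_\Lambda\ell_\nu$, an interval of length at most $CL$. By Lemma~\ref{lem:tiles}, $\int e_t\,dt\le CJL^{d-1}$. Since $d\ge2$ and $\tau_L\to\tau$ uniformly on the unit sphere, \eqref{eq:cell} follows for large $L$.
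\end{proof}

\section{Proof of Proposition~\ref{prop:main}}\label{sec:central}

\subsection{The cost of one droplet}

\begin{lemma}\label{lem:liminf}
Let $R\to\infty$, $h\to0$ and $hR\to\infty$. Let $T$ be finite, with $|\partial T|=O(R^{d-1})$ and $f_T\to\one_\Omega$ in $L^1_{\mathrm{loc}}$. Let $\Lambda$ be a finite set containing a ball around $o$ whose radius divided by $R$ tends to infinity. Then
\[
\liminf R^{1-d}F_h^\Lambda(T)\ge\Per(\Omega).
\]
\end{lemma}

\begin{proof}
Call the left-hand side $a$. Replacing $T$ by $T^{[1]}$ changes its cost by $O(hR^{d-1})$ and preserves the limit, by Lemmas~\ref{lem:poincare} and~\ref{lem:basic}(b). So we assume that $T$ is a union of fibres of $\pi$.

Fix a smooth, compactly supported probability density $\rho$ on $\RR^m$, and define
\[
u=\frac1{N_R}\sum_{g\in\Gamma}\rho(\delta_{1/R}g)\one_{gT},\qquad N_R=\sum_{g\in\Gamma}\rho(\delta_{1/R}g)\sim R^d .
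\]
Then $u(x)=U_R([x])$, where
\[
U_R(\xi)=\frac1{N_R}\sum_{y\in\pi(T)}\rho\big(\xi\cdot_R(\delta_{1/R}y)^{-1}\big)
\]
and the inverse is taken for $\cdot_R$. The kernels $\rho(\xi\cdot_R\eta^{-1})$ converge to $\rho(\xi*\eta^{-1})$ locally uniformly, with all their derivatives. For $\xi$ in a compact set, they vanish unless $\eta$ lies in a fixed compact set. Since $f_T\to\one_\Omega$ in $L^1_{\mathrm{loc}}$, we get
\[
U_R\to U\ \text{ in }C^1_{\mathrm{loc}},\qquad\text{where }U(\xi)=\int_\Omega\rho(\xi*\eta^{-1})\,d\eta .
\]

Fix $M\ge2$ and a compact box $\mathsf K\subset\RR^m$. Let $L=\lceil M/h\rceil$, so that $L\to\infty$, $L=o(R)$ and $M/L\le h$. Let $\Lambda'$ be the union of the $L$-tiles whose corner $z$ satisfies $\xi_z:=\delta_{1/R}z\in\mathsf K$. For every $g$ contributing to $u$, the set $g^{-1}\Lambda'$ lies within distance $O(R)$ of $o$, hence in $\Lambda$ for large $R$. By Proposition~\ref{prop:convex} and Lemma~\ref{lem:basic}(a),
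\[
\sum_zF_{M/L}^{z\Lambda_L}(u)\le F_h^{\Lambda'}(u)\le\frac1{N_R}\sum_g\rho(\delta_{1/R}g)F_h^{g^{-1}\Lambda'}(T)\le F_h^\Lambda(T).
\]
By Lemmas~\ref{lem:taylor} and~\ref{lem:basic}(b), uniformly in $z$,
\[
F_{M/L}^{z\Lambda_L}(u)=R^{-1}F_{M/L}^{\Lambda_L}(\ell_{\nabla U(\xi_z)})+o(L^d/R).
\]
The points $\xi_z$ form a rectangular grid whose mesh tends to zero and whose cells have volume $(L/R)^d$. So \eqref{eq:cell} and the convergence of Riemann sums give
\[
a\ge\int_{\mathsf K}\Big(\tau(\nabla U)-C|\nabla U|\frac{\log M}{\sqrt M}\Big).
\]
Letting $M\to\infty$ and then $\mathsf K\uparrow\RR^m$, we obtain $\int\tau(\nabla U)\le a$.

It remains to truncate $U$. We have $\int U=|\Omega|<\infty$. Take $\chi\in C_c^\infty$ with values in $[0,1]$ and equal to $1$ near $0$, and let $\chi_s=\chi\circ\delta_{1/s}$. Then $|\nabla\chi_s|=O(1/s)$. As $s\to\infty$, we get $\int\tau(\nabla(\chi_sU))\le a+o(1)$ and $\chi_sU\to U$ in $L^1$. Finally, $U\to\one_\Omega$ in $L^1$ as the support of $\rho$ shrinks to $0$. Hence $\Per(\Omega)\le a$.
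\end{proof}

\subsection{Several droplets}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We have $F_h^V(T)\le\beta|\partial T|$, and $|T|=O(R^d)$ by Lemma~\ref{lem:poincare}. So we may assume that $R^{1-d}F^V_h(T)\to a$ and $|T|/(\kappa R^d)\to v$, with $a<\infty$ and $1\le v<\infty$.

Fix a small $\varepsilon>0$ and let $L=\lceil\varepsilon R\rceil$. The set $T^{[L]}$ consists of boundedly many tiles, and it contains all but $CK\varepsilon R^d$ vertices of $T$. Along a subsequence, the number of these tiles is constant and their mutual distances divided by $R$ converge in $[0,\infty]$. Call two tiles equivalent when this limit is finite, and pick a corner $z_i$ in each class. By Lemma~\ref{lem:compact}, along a further subsequence $f_{z_i^{-1}T}\to\one_{\Omega_i}$ in $L^1_{\mathrm{loc}}$ for every $i$. By construction,
\[
v-CK\varepsilon\le\sum_i|\Omega_i|\le v .
\]
We can centre at the vertices $z_io$ disjoint balls whose radii divided by $R$ tend to infinity. Lemmas~\ref{lem:basic}(a) and~\ref{lem:liminf}, followed by \eqref{eq:iso}, give
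\begin{equation}\label{eq:profiles}
a\ge\sum_i\Per(\Omega_i)\ge I\sum_i|\Omega_i|^{(d-1)/d}\ge I\,\frac{v-CK\varepsilon}{\max_i|\Omega_i|^{1/d}} .
\end{equation}
Bounding the maximum by $v$ and letting $\varepsilon\to0$ yields $a\ge Iv^{(d-1)/d}\ge I$.

Suppose now that $a=I>0$. Then $v=1$, and \eqref{eq:profiles} gives $\max_i|\Omega_i|\ge(1-CK\varepsilon)^d$. Choose $\varepsilon$ so that this exceeds $1/2$. We obtain a subsequence, elements $z\in\Gamma$, and a local limit $\one_\Omega$ of $f_{z^{-1}T}$ with $|\Omega|>1/2$ and $\Per(\Omega)\le I$.

Repeat the construction along this subsequence with any $\varepsilon'<\varepsilon$. It gives $z'$ and $\Omega'$ with $|\Omega'|\ge(1-CK\varepsilon')^d$. Since $|\Omega|+|\Omega'|>v$, we must have $\dist(zo,z'o)=O(R)$. Every ball of radius $O(R)$ around $z'o$ is then contained in such a ball around $zo$, so $|\Omega|\ge|\Omega'|$. Letting $\varepsilon'\to0$ shows that $|\Omega|=1$. Thus $\Omega$ is a minimiser. As $\int f_{z^{-1}T}\to|\Omega|$, the convergence holds in $L^1$.
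\end{proof}

\section{A priori bound on closed cutsets}\label{sec:cutset}

Proposition~\ref{prop:main} cannot be applied to $\cC_o$ itself, whose boundary is typically comparable to its volume. The following statement provides a substitute. On $\ZZ^d$, arguments of this kind appear in \cite{KZ,Zhang}.

\begin{proposition}\label{prop:cutset}
There is $c>0$ such that, for all large $s$, the following holds with probability at least $1-e^{-cs}$. If $\cC_o$ is finite, it is contained in a finite connected set $T$ such that $|\partial T|\le s$ and all edges of $\partial T$ are closed.
\end{proposition}

Call a vertex $v$ \emph{$k$-good} if
\begin{itemize}
\item an open path joins $B_k(v)$ to a vertex at distance $10k$ from $v$, and
\item any two vertices of $B_{2k}(v)$ whose clusters leave $B_{5k}(v)$ are joined by an open path in $B_{5k}(v)$.
\end{itemize}
Otherwise call it \emph{$k$-bad}. This depends only on the edges in $B_{10k}(v)$. By \cite[Proposition 1.3]{CMT}, for all large $k$,
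\begin{equation}\label{eq:good}
\Pp[v\text{ is $k$-bad}]\le e^{-\sqrt{10k}} .
\end{equation}
If $v$ is good, exactly one cluster meets $B_{2k}(v)$ and leaves $B_{5k}(v)$. We denote it by $\cK(v)$. It meets $B_k(v)$. The following gluing property is standard.

\begin{lemma}\label{lem:glue}
Let $v_0,\dots,v_j$ be $k$-good, with $\dist(v_i,v_{i+1})\le k$ for all $i<j$. Then any $x\in\cK(v_0)\cap B_{2k}(v_0)$ and $y\in\cK(v_j)\cap B_{2k}(v_j)$ are joined by an open path in $\bigcup_iB_{5k}(v_i)$. In particular, $\cK(v_0)=\cK(v_j)$.
\end{lemma}

\begin{proof}
Pick $x_i\in B_k(v_i)$ connected to distance $10k$ from $v_i$. Both $x_i$ and $x_{i+1}$ lie in $B_{2k}(v_i)$, and their clusters leave $B_{5k}(v_i)$. So they are connected in $B_{5k}(v_i)$. The same applies to the pairs $x,x_0$ and $x_j,y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cutset}]
Fix $k\ge k_0+2$ such that \eqref{eq:good} holds and $e|B_{51k}||B_{2k}|e^{-\sqrt{10k}}\le1/2$. Call a vertex \emph{dirty} if it is within distance $2k$ of a bad vertex.

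\medskip\noindent\emph{Step 1: dirty components are small.}
In a connected set of $j$ vertices containing $v$, take a maximal subset containing $v$ whose mutual distances exceed $25k$. It is $51k$-connected and has at least $i=\lceil j/|B_{25k}|\rceil$ elements. These elements are dirty independently, each with probability at most $|B_{2k}|e^{-\sqrt{10k}}$. There are at most $(e|B_{51k}|)^i$ sets of size $i$ that contain $v$ and are $51k$-connected. Hence
\begin{equation}\label{eq:peierls}
\Pp[v\text{ lies in a connected set of at least $j$ dirty vertices}]\le2^{-j/|B_{25k}|}.
\end{equation}
In particular, all components of the dirty set are almost surely finite.

\medskip\noindent\emph{Step 2: a dirty component surrounds $\cC_o$.}
Suppose $\cC_o$ is finite. If $|\cC_o|\le|B_{5k}|$, take $T=\cC_o$. Otherwise, let $A$ be the $k$-neighbourhood of $\cC_o$ together with the finite components of its complement. Both $A$ and $V\setminus A$ are connected. Let $\Pi=\din(V\setminus A)$.

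Each $v\in\Pi$ is at distance $k+1$ from $\cC_o$. If $v$ were good, we would have $\cK(v)=\cC_o$, although $\cC_o$ misses $B_k(v)$. So $\Pi$ consists of bad vertices. It is $k$-connected by Lemma~\ref{lem:timar}. Its $2k$-neighbourhood therefore lies in one component $W$ of the dirty set, and $W$ meets $\cC_o$.

The set $W$ meets both halves of a bi-infinite geodesic through $o$, so $\dist(o,W)\le|W|$. By \eqref{eq:peierls} and polynomial growth, the probability that $W$ is defined and has at least $j$ vertices is at most
\begin{equation}\label{eq:W}
\sum_{j'\ge j}|B_{j'}|\,2^{-j'/|B_{25k}|}\le Ce^{-cj}.
\end{equation}

\noindent\emph{Step 3: construction of $T$.}
Let $O$ be a component of $V\setminus W$. Its complement is connected. Each edge of $\partial O$ has an endpoint that is not dirty, so both its endpoints are good. By Lemmas~\ref{lem:timar} and~\ref{lem:glue}, all these endpoints $v$ have the same cluster $\cK(v)$, which we call $\cK(O)$. Let $W^+$ be the $5k$-neighbourhood of $W$. Then:
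\begin{equation}\label{eq:star}
\text{a cluster that meets $O$, $V\setminus O$ and $V\setminus W^+$ is equal to $\cK(O)$.}
\end{equation}
Indeed, such a cluster contains an endpoint $v\in W$ of an edge of $\partial O$, and it leaves $B_{5k}(v)$.

Let $S$ be the union of the components $O$ with $\cK(O)=\cC_o$. The infinite component of $V\setminus W$ avoids $\Pi$, hence $A$. Its vertices are thus at distance more than $k$ from $\cC_o$, so it is not part of $S$. Therefore $S$ is finite. Define
\[
T_0=\cC_o\cup\bigcup_{x\in S}\cC_x .
\]
This is a union of clusters, so $\partial T_0$ is closed.

We claim that $T_0\subset S\cup W^+$. Let $y\in T_0\setminus W^+$. If $y\in\cC_o$, apply \eqref{eq:star} to $\cC_o$, which meets $W$, and to the component $O$ containing $y$. This gives $\cK(O)=\cC_o$, so $y\in S$. Otherwise $\cC_y$ meets a component $O\subset S$ and differs from $\cK(O)=\cC_o$. By \eqref{eq:star} it is contained in $O$, and again $y\in S$.

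Thus $S\subset T_0\subset S\cup W^+$. So $T_0$ is finite and each edge of $\partial T_0$ touches $W^+$, whence $|\partial T_0|\le\Delta|B_{5k}||W|$. Let $T$ be the component of $o$ in the subgraph of $G$ induced by $T_0$. Then $\cC_o\subset T$ and $\partial T\subset\partial T_0$, and \eqref{eq:W} concludes the proof.
\end{proof}

\section{Proof of the volume asymptotics: the optimal droplet}\label{sec:volume}

In this section $R=(n/\kappa\theta)^{1/d}$ and $n\to\infty$.

\subsection{Lower bound}

\begin{lemma}\label{lem:test}
For every $\varepsilon>0$, there are a connected open set $\Omega\ni0$ with $|\Omega|>1$ and a function $U\in C_c^\infty(\RR^m)$ with values in $[0,1]$, such that $U=1$ on $\Omega$ and $\int\tau(\nabla U)\le I+\varepsilon$.
\end{lemma}

\begin{proof}
Write $\nabla=(X_1,\dots,X_r)$, where the $X_i$ are smooth vector fields. For a bounded open set $O$ with smooth boundary and Euclidean unit normal $\mathbf n$, define the surface integral
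\[
\sigma(O)=\int_{\partial O}\tau(\langle X_1,\mathbf n\rangle,\dots,\langle X_r,\mathbf n\rangle).
\]
Let $\eta>0$ be small. By definition of $I$, there is $U_0\in C_c^\infty$ with $\int\tau(\nabla U_0)\le I+\eta$ and $|\{U_0>1-\eta\}|\ge1-\eta$. By the Euclidean coarea formula and Sard's theorem, there is a regular value $t\in(0,1-\eta)$ such that $O=\{U_0>t\}$ satisfies $\sigma(O)\le(I+\eta)/(1-\eta)$. Both $\sigma$ and the volume are additive over the components of $O$, and $v\mapsto v^{(d-1)/d}$ is subadditive. So some component $\Omega$ satisfies
\[
\sigma(\Omega)\le(I+\eta)(1-\eta)^{-2}|\Omega|^{(d-1)/d}.
\]
Let $\psi$ be smooth and nonincreasing, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. For small $s$, the function $U=\psi(\dist_{\mathrm{Eucl}}(\cdot,\Omega)/s)$ is smooth, and $\int\tau(\nabla U)\to\sigma(\Omega)$ as $s\to0$. The ratio $\int\tau(\nabla U)/|\Omega|^{(d-1)/d}$ is invariant under left translations and dilations. Use these to arrange that $0\in\Omega$ and that $|\Omega|$ is slightly larger than $1$.
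\end{proof}

\begin{proposition}\label{prop:lower}
We have $\Pp[n\le|\cC_o|<\infty]\ge\exp(-(I+o(1))R^{d-1})$.
\end{proposition}

\begin{proof}
Take $\varepsilon,\Omega,U$ as in Lemma~\ref{lem:test}, and let $u(x)=U([x])$.

\medskip\noindent\emph{Step 1: making the cluster finite.}
Fix $L$. For finite $S\subset V$, let $\mathcal D(S)$ be the event that the edges of $\partial S$ between different $L$-tiles are closed and that the event defining $D^\Lambda(S)$ occurs in each $L$-tile $\Lambda$. By independence,
\[
\int_0^1-\log\Pp[\mathcal D(\{u>t\})]\,dt=\sum_\Lambda D^\Lambda(u)+\beta\sum_{xy}|u(x)-u(y)|,
\]
where the last sum is over edges between different tiles. Only $O((R/L)^d)$ tiles contribute, each has $O(L^{d-1})$ boundary edges, and $|u(x)-u(y)|=O(1/R)$. So the last sum is at most $C_UR^{d-1}/L$ for large $R$, with $C_U$ independent of $L$.

The seminorm $D^{\Lambda_L}$ is continuous. By Lemma~\ref{lem:taylor}, the tile with corner $z$ therefore contributes $R^{-1}L^d(\tau_L(\nabla U(\delta_{1/R}z))+o(1))$ to the first sum. That sum is thus $R^{d-1}(\int\tau_L(\nabla U)+o(1))$. Choosing $L$ large, we find for all large $n$ some $t\in(0,1)$ such that $S=\{u>t\}$ satisfies
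\[
\Pp[\mathcal D(S)]\ge\exp(-(I+2\varepsilon)R^{d-1}).
\]
For large $n$ the tile of $o$ is contained in $S$. On $\mathcal D(S)$, as in Lemma~\ref{lem:basic}(c), an open path from $o$ visits the inner boundaries of tiles only at vertices of $S$. Hence $\cC_o$ is finite.

\medskip\noindent\emph{Step 2: making the cluster large.}
Choose a connected finite union of compact boxes $\mathsf K\subset\Omega$ with $0\in\mathsf K$ and $|\mathsf K|>1$, and a compact neighbourhood $\mathsf K'\subset\Omega$ of $\mathsf K$. Let $Y=\{x:[x]\in\mathsf K\}$, $Y'=\{x:[x]\in\mathsf K'\}$ and $k=\lceil\sqrt R\rceil$. For large $n$, every $x\in Y$ is joined to $o$ by a path of $G$ whose $5k$-neighbourhood lies in $Y'$. To see this, discretise finely a curve in $\mathsf K$ from $0$ to $[x]$, approximate its points by vertices, join these by geodesics, and use \eqref{eq:unif}.

By \eqref{eq:good}, all vertices of $Y'$ are $k$-good with probability $1-o(1)$. The number of $x\in Y$ with $\cC_x\not\subset B_{5k}(x)$ has mean at least $\theta|Y|=(|\mathsf K|+o(1))n$. Its variance is at most $|Y||B_{10k+2}|=o(n^2)$. So it exceeds $n$ with probability $1-o(1)$. If both events occur and $\cC_o\not\subset B_{5k}$, then by Lemma~\ref{lem:glue} the origin is connected inside $Y'$ to at least $n$ vertices.

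This last event therefore has probability at least $\theta-o(1)$, and it depends only on the edges inside $Y'$. For large $n$, every $L$-tile meeting $Y'$ is contained in $S$, so $\mathcal D(S)$ does not depend on these edges. Multiply the two probabilities and let $\varepsilon\to0$.
\end{proof}

Proposition~\ref{prop:lower} and \eqref{eq:CMT} imply that $I>0$.

It follows that $\tau$ is a norm. Indeed, suppose that $\tau(\nu)=0$ with $\nu\ne0$. The function $l(\xi)=\sum_{i\le r}\nu_i\xi_i$ has $\nabla l=\nu$. Let $\Omega_s$ be the intersection of the Euclidean unit ball with $\{|l|<s\}$. Approximate its indicator by products $\chi\cdot(\psi\circ l)$, with $\chi$ a radial cutoff and $0\le\psi\le\one_{[-s,s]}$. The derivative of $\psi$ does not contribute to $\tau$, so $\Per(\Omega_s)=O(s)$ as $s\to0$. Since $|\Omega_s|\asymp s$, this contradicts \eqref{eq:iso}.

\subsection{Upper bound and shape}

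\begin{proof}[Proof of Theorems~\ref{thm:volume} and~\ref{thm:shape}]
Let $K=(I+1)/c$, with $c$ from Proposition~\ref{prop:cutset}. Set
\[
L=\lceil R^{1-\frac1{2d}}\rceil,\qquad h=R^{-1+\frac1{4d}},\qquad k=\lceil\log R\rceil,\qquad\theta_n=\Pp[\cC_o\not\subset B_k]+\tfrac1k .
\]
Then $hL\to0$, $hR\to\infty$ and $\theta_n\to\theta$. Call a pair $(A,T)$ \emph{admissible} if
\begin{itemize}
\item $o\in A\subset T$ and $|A|\ge n$;
\item $T$ is finite and connected, and $|\partial T|\le KR^{d-1}$;
\item $|A\cap\Lambda|\le\theta_n|\Lambda|$ for every $L$-tile $\Lambda$.
\end{itemize}
By Lemma~\ref{lem:poincare}, the first two conditions imply
\[
|T|\le CR^d,\qquad T\subset B_{CR^d},\qquad|T\triangle T^{[L]}|\le b:=CLR^{d-1}.
\]
Note that $b=o(R^d)$ and $hb=o(R^{d-1})$. For an admissible pair, $n\le\theta_n|T^{[L]}|+b$, so $|T|\ge(1-o(1))\kappa R^d$. Thus Proposition~\ref{prop:main} applies to every sequence of admissible pairs.

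\medskip\noindent\emph{Step 1: reduction to admissible pairs.}
Split an $L$-tile $\Lambda$ into at most $q=|B_{2k+2}|$ classes, within each of which mutual distances exceed $2k+2$. In each class, the events $\{\cC_x\not\subset B_k(x)\}$ are independent. If more than $\theta_n|\Lambda|$ of them occur in $\Lambda$, the count in some class exceeds its mean by $|\Lambda|/(kq)$. By Hoeffding's inequality, this has probability at most
\[
q\exp\big(-2|\Lambda|/(kq)^2\big)\le\exp\big(-R^{d-1/2}/(\log R)^C\big).
\]
Only polynomially many tiles meet $B_{CR^d}$. Also, if $|\cC_o|\ge n>|B_k|$, every $x\in\cC_o$ satisfies $\cC_x\not\subset B_k(x)$. Combine this with Proposition~\ref{prop:cutset} for $s=KR^{d-1}$. Outside an event of probability at most $2e^{-(I+1)R^{d-1}}$, the event $\{n\le|\cC_o|<\infty\}$ implies that there is an admissible pair $(\cC_o,T)$ with $\partial T$ closed.

\medskip\noindent\emph{Step 2: a union bound.}
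We claim that, for each fixed $a$,
\begin{equation}\label{eq:union}
\Pp\big[\exists\text{ admissible }(A,T):\ \partial T\text{ closed},\ F^V_h(T)\ge aR^{d-1}\big]\le e^{-(a-o(1))R^{d-1}}.
\end{equation}
Group the sets $T$ with $F^V_h(T)\ge aR^{d-1}$ according to $S=T^{[L]}$. Each $S$ is a union of $O(R^{1/2})$ tiles meeting $B_{CR^d}$. So there are $\exp(O(R^{1/2}\log R))=\exp(o(R^{d-1}))$ groups. By Lemma~\ref{lem:basic}(b), each such $S$ satisfies $F^V_h(S)\ge aR^{d-1}-hb$.

Suppose some $T$ in the group of $S$ has closed boundary. Given the edges, $T\triangle S$ carries no mark with probability at least $e^{-hb}$, and in that case the event defining $F_h^V(S)$ occurs. Hence the group contributes at most $e^{hb-F^V_h(S)}\le e^{2hb-aR^{d-1}}$. This proves \eqref{eq:union}.

\medskip\noindent\emph{Step 3: the rate.}
Let $a<I$. By Proposition~\ref{prop:main}, for large $n$ every admissible pair satisfies $F^V_h(T)\ge aR^{d-1}$. Steps 1 and 2 then give $\Pp[n\le|\cC_o|<\infty]\le e^{-(a-o(1))R^{d-1}}$. With Proposition~\ref{prop:lower}, this proves Theorem~\ref{thm:volume}.

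\medskip\noindent\emph{Step 4: the shape.}
Fix $\eta\in(0,1)$ and condition on $n\le|\cC_o|<\infty$. By Steps 1 and 2 and Proposition~\ref{prop:lower}, with conditional probability at least $1-e^{-(\eta-o(1))R^{d-1}}$ there is an admissible pair $(\cC_o,T)$ with
\begin{equation}\label{eq:cheap}
F^V_h(T)\le(I+\eta)R^{d-1}.
\end{equation}
In particular such pairs exist for large $n$, for every $\eta$. So minimisers exist, by Proposition~\ref{prop:main}.

It remains to show that, given $\varepsilon$, there is $\eta$ such that for large $n$ every admissible pair $(A,T)$ satisfying \eqref{eq:cheap} has $\mathsf{err}_n(A)<\varepsilon$. Otherwise there is a sequence of admissible pairs with $R^{1-d}F^V_h(T)\to I$ and $\mathsf{err}_n(A)\ge\varepsilon$. By Proposition~\ref{prop:main}, along a subsequence $f_{gT}\to\one_\Omega$ in $L^1$, with $\Omega$ a minimiser. Then $\lambda_{T,g}$ converges weakly to $\theta^{-1}\one_\Omega\,d\xi$. As $\lambda_{A,g}\le\lambda_{T,g}$, a subsequence of $\lambda_{A,g}$ converges weakly to a measure $\lambda$ carried by $\Omega$, of total mass at least $1$.

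The images of the $L$-tiles under $g$ partition $V$ and have diameter $o(R)$. The set $gA$ has density at most $\theta_n$ in each of them. Testing against nonnegative continuous functions of compact support and using \eqref{eq:unif}, we see that $\lambda$ is at most Lebesgue measure. Since $|\Omega|=1$, it follows that $\lambda=\one_\Omega\,d\xi$. This contradicts $\mathsf{err}_n(A)\ge\varepsilon$.
\end{proof}

\section{Proof of the radius asymptotics: cutting at a thin sphere}\label{sec:radius}

Now $G$ is any infinite transitive graph and $p\in(p_c,1)$. For real $t\ge0$, let
\[
a(t)=\Pp\Big[|\cC_o|<\infty,\ \max_{x\in\cC_o}\dist(o,x)\ge t\Big],\qquad\phi(t)=-\log a(t).
\]
The probability in Theorem~\ref{thm:radius} lies between $a(n+1)$ and $a(n)$. For large $t$ we have $ct\le\phi(t)\le Ct$, by \eqref{eq:DERST} and by forcing $\cC_o$ to be a geodesic segment. So it suffices to prove that $\phi(t)/t$ converges.

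By \cite[Corollary 1.5]{TT}, either $|B_n|\ge cn^3$ for all $n$, or $|B_n|=O(n^2)$. We treat the two cases in turn.

\subsection{At least cubic growth}

Here $\Phi(n)\ge cn^{2/3}$. For unimodular $G$ this follows from \cite[Lemma 7.2]{LMS}, and a nonunimodular transitive graph is nonamenable \cite{SW}. By \eqref{eq:DERST}, a finite cluster of radius $N$ therefore typically has $O(N^{3/2})$ vertices. This lets us cut it cheaply.

\begin{lemma}\label{lem:cut}
For all large $N$ and all $s,t\ge0$ with $s+t\le N-N^{4/5}$,
\[
\phi(N)\ge\phi(s)+\phi(t)-N^{4/5}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:DERST} there is a constant $K$ such that $v=KN^{3/2}$ satisfies $\Pp[v<|\cC_o|<\infty]\le a(N)/2$. So with probability at least $a(N)/2$, the cluster $\cC_o$ reaches distance $N$ and has at most $v$ vertices. Assume this, and set $k=\lceil2KN^{3/4}\rceil$. There is an integer $j\in[s,s+N^{3/4}]$ such that
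\[
Y=\{x\in\cC_o:\dist(o,x)=j+1\}
\]
has at most $k$ elements. Note that $N-j-1\ge t$.

Consider the subgraph of $G$ induced by $\cC_o\setminus B_j$, with its closed edges as well as its open ones. Let $A'$ be a component of it that reaches distance $N$ from $o$. Let $A$ be the open cluster of $o$ in $V\setminus A'$. An edge from $A'$ to $\cC_o\setminus A'$ must end in $B_j$, so it starts in $Y$. This applies to all edges between $A'$ and $A$, and to all open edges of $\partial A'$. An open path from $o$ to $A'$ first enters $A'$ at some $x\in Y$, coming from $A$. Hence the triple $(A,x,A')$ has the following properties:
\begin{itemize}
\item $A$ and $A'$ are disjoint, connected in $G$, of size at most $v$, and joined by at most $\Delta k$ edges;
\item $A$ contains $o$ and a vertex at distance at least $s$ from $o$;
\item $x$ is adjacent to $A$, and $A'$ contains $x$ and a vertex at distance at least $t$ from $x$.
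\end{itemize}
Moreover, since every open cluster in $A'$ meets $Y$, the following events occur:
\begin{enumerate}[label=(\roman*)]
\item the open edges inside $A$ connect $A$, and the edges of $\partial A\setminus\partial A'$ are closed;
\item there are at most $k$ open clusters in $A'$, and at most $\Delta k$ edges of $\partial A'$ are open.
\end{enumerate}

Fix a triple with the three properties above. The events (i) and (ii) depend on disjoint sets of edges. The first has probability at most $e^{\beta\Delta k}\Pp[\cC_o=A]$. On the second, we can obtain $\cC_x=A'$ by opening at most $k$ edges inside $A'$ and closing at most $\Delta k$ edges of $\partial A'$. At most $\Delta v$ edges touch $A'$, so (ii) has probability at most $(Cv)^{(\Delta+1)k}\Pp[\cC_x=A']$. Summing over $A'$, then over the at most $\Delta v$ choices of $x$, and then over $A$, we get
\[
\tfrac12a(N)\le\Delta v\,e^{\beta\Delta k}(Cv)^{(\Delta+1)k}\,a(s)\,a(t).
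\]
The prefactor is $\exp(O(N^{3/4}\log N))$, which proves the lemma.
\end{proof}

We conclude with a variant of Fekete's argument. Fix $n$ large. For $i\ge1$ put
\[
e_i=25n^{4/5}(i-i^{4/5}),\qquad N_i=in+e_i\le2in .
\]
For $i\ge2$, write $i=i'+i''$ with $i',i''\le2i/3$. Then
\[
e_i-e_{i'}-e_{i''}\ge25\big((3/2)^{1/5}-1\big)(in)^{4/5}\ge2(in)^{4/5}\ge N_i^{4/5}.
\]
So Lemma~\ref{lem:cut} applies with $(N,s,t)=(N_i,N_{i'},N_{i''})$, and induction gives $\phi(N_i)\ge i\phi(n)-e_i$. Since $\phi$ is nondecreasing and $e_i\le25in^{4/5}$,
\[
\liminf_{t\to\infty}\frac{\phi(t)}t\ge\frac{\phi(n)-25n^{4/5}}{n+25n^{4/5}} .
\]
Taking the upper limit in $n$ shows that $\phi(t)/t$ converges.

\subsection{Quadratic growth}

If $|B_n|=O(n^2)$, then $d=2$, since graphs of linear growth have $p_c=1$. In the notation of Section~\ref{sec:context}, $\Gamma$ is then the abelian group $\ZZ^2$. We adapt the lattice method of gluing clusters at extreme points \cite{CCN}. For $\nu\ne0$, let
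\[
a_\nu(s)=\Pp\big[|\cC_o|<\infty,\ \max_{\cC_o}\ell_\nu\ge s\big].
\]

\begin{lemma}\label{lem:planar}
The limit $\mu_\nu=\lim_{s\to\infty}-s^{-1}\log a_\nu(s)$ exists in $[0,\infty)$.
\end{lemma}

\begin{proof}
Constants may depend on $\nu$. Let $s,t\ge1$. We have $a_\nu(s)\ge e^{-Cs}$, by forcing $\cC_o$ to be a path. By \eqref{eq:CMT}, for a large constant $K$, clusters of size at most $v=K(s+t)^2$ account for at least half of $a_\nu(s)$ and of $a_\nu(t)$. Let $A$ and $A'$ be possible values of $\cC_o$ of size at most $v$, with $\max_A\ell_\nu\ge s$ and $\max_{A'}\ell_\nu\ge t$.

Let $x$ maximise $\ell_\nu$ on $A$, and let $y$ minimise it on $A'$, so that $\ell_\nu(y)\le0$. Fix $g_0\in\ZZ^2$ such that $\langle\nu,g_0\rangle$ exceeds the Lipschitz constant of $\ell_\nu$, and let $g=\pi(x)-\pi(y)+g_0$. The distance between $A$ and $gA'$ is at least $2$ and at most $C$, and $\max_{gA'}\ell_\nu\ge s+t$. Let $\gamma$ be the set of inner vertices of a shortest path between them, and let $A''=A\cup\gamma\cup gA'$. Then
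\[
\Pp[\cC_o=A'']\ge c\,\Pp[\cC_o=A]\,\Pp[\cC_o=A'].
\]
The pair $(A,A')$ is determined by $A''$, $\gamma$ and $g$, since $A$ and $gA'$ are the two components of $A''\setminus\gamma$. Given $A''$, there are at most $Cv$ choices for $\gamma$, and at most $Cv$ choices for $g\in\pi(A'')$. Therefore
\[
a_\nu(s+t)\ge c(s+t)^{-4}a_\nu(s)a_\nu(t).
\]
The lemma of de Bruijn and Erd\H os \cite{dBE} states that $y_n/n$ converges in $[-\infty,\infty)$ whenever $y_{n+n'}\le y_n+y_{n'}+f(n+n')$, with $f$ nonnegative, nondecreasing and $\sum f(n)/n^2<\infty$. Apply it to $y_n=-\log a_\nu(n)\ge0$, and use monotonicity to pass to real $s$.
\end{proof}

The function $g\mapsto\max\{\dist(x,y):\pi(x)=0,\ \pi(y)=g\}$ on $\ZZ^2$ is symmetric and subadditive, and it grows linearly by \eqref{eq:QI}. So there is a norm $\|\cdot\|_*$ on $\RR^2$ such that $\dist(o,x)\sim\|\pi(x)\|_*$ as $x\to\infty$. Given $\varepsilon>0$, choose a finite set $\mathcal N$ of nonzero vectors with
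\[
\max_{\nu\in\mathcal N}\langle\nu,\cdot\rangle\le\|\cdot\|_*\le(1+\varepsilon)\max_{\nu\in\mathcal N}\langle\nu,\cdot\rangle .
\]
For large $t$,
\[
\max_{\nu\in\mathcal N}a_\nu\big((1+\varepsilon)t\big)\le a(t)\le\sum_{\nu\in\mathcal N}a_\nu\big(t/(1+2\varepsilon)\big).
\]
By Lemma~\ref{lem:planar},
\[
\limsup_{t\to\infty}\frac{\phi(t)}t\le(1+\varepsilon)\min_{\nu\in\mathcal N}\mu_\nu\le(1+\varepsilon)(1+2\varepsilon)\liminf_{t\to\infty}\frac{\phi(t)}t .
\]
Letting $\varepsilon\to0$ completes the proof of Theorem~\ref{thm:radius}.\qed

\end{document}
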